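\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\ab}{\mathrm{a}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Cen}{\mathbf{C}}
\newcommand{\Fit}{\mathbf{F}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\Nor}{\mathbf{N}}
\newcommand{\OO}{\mathbf{O}}
\newcommand{\POmega}{\mathrm{P\Omega}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ZZ}{\mathbf{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{A local bound on $s$ for $s$-arc-transitive digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

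\begin{abstract}
In contrast with graphs, digraphs can be $s$-arc-transitive for arbitrarily large $s$. We prove that this forces the vertex-stabilizer to have a long chain of normal subgroups: for every vertex-transitive $s$-arc-transitive digraph of valency at least $2$ with finite vertex-stabilizer, $s$ is bounded by a function of the chief length of the stabilizer. The bound is independent of the valency, and the digraph may be imprimitive or infinite. As an application, we obtain an absolute upper bound on $s$ for finite vertex-primitive $s$-arc-transitive digraphs other than directed cycles.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{digraph} $\Gamma$ we mean a set $V(\Gamma)$ of vertices carrying an irreflexive antisymmetric relation $\to$. An \emph{$s$-arc} is a sequence of vertices $v_0\to v_1\to\dots\to v_s$. If $G\leq\Aut(\Gamma)$ is transitive on the $s$-arcs, then $\Gamma$ is called \emph{$(G,s)$-arc-transitive}. We always require $G$ to be transitive on the vertices as well, and the number of out-neighbors of a vertex is then the \emph{valency} of $\Gamma$. If $G$ is primitive on $V(\Gamma)$, then $\Gamma$ is \emph{$G$-vertex-primitive}. The prefix $G$ is omitted when $G=\Aut(\Gamma)$.

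Weiss~\cite{Weiss} proved that $s\leq7$ for finite $s$-arc-transitive graphs of valency at least $3$. This is a local theorem, in that it comes from the structure of the vertex-stabilizer. For digraphs there is no absolute bound, as Praeger~\cite{Praeger} showed, and attention has turned to global hypotheses. The first vertex-primitive $2$-arc-transitive digraphs other than directed cycles were found by Giudici, Li and Xia~\cite{GLX2017}, and they prompted the following question (see~\cite{GX2018}).

\begin{question}\label{Question}
Apart from directed cycles, do finite vertex-primitive $s$-arc-transitive digraphs exist for only finitely many $s$?
\end{question}

Giudici and Xia~\cite[Corollary~1.6]{GX2018} reduced Question~\ref{Question} to almost simple groups. The bound $s\leq2$ has since been proved when the socle is alternating~\cite{CCGLPX,PWY}, linear~\cite{GLX2019}, symplectic~\cite{CGP2025} or exceptional of Lie type~\cite{CGP2023,CY,YC}. Li, Shi, Wang and Xia~\cite{LSWX} proved it for all vertex-primitive Cayley digraphs. These papers work through the maximal subgroups of the groups concerned. They leave open the unitary and orthogonal groups, and they do not identify a property of an abstract group that prevents it from being a vertex-stabilizer when $s$ is large.

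In this paper we give such a property. The \emph{chief length} $\ell(H)$ of a finite group $H$ is the number of factors in a chief series of $H$. Our main result is a Weiss-type theorem for digraphs with no global hypothesis.

\begin{theorem}\label{ThmMain}
There is a function $f$ with the following property. If $\Gamma$ is a $(G,s)$-arc-transitive digraph of valency at least $2$, finite or infinite, and the vertex-stabilizer $G_v$ is finite, then
\[
s\leq f(\ell(G_v)).
\]
\end{theorem}

Any such function satisfies $f(c)\geq2c$ (Example~\ref{ExLower}). One might hope to obtain the required normal subgroups as the kernels of $G_v$ on balls of increasing radius. This is not possible: Example~\ref{ExFaithful} gives, for every $s$, a $(G,s)$-arc-transitive digraph in which $G_v$ is metabelian and acts faithfully both on the out-neighbors and on the in-neighbors of $v$. In particular, chief length cannot be replaced by derived length or Fitting height.

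A maximal subgroup of an almost simple group can have large chief length only because of abelian sections of a simple kind. Dealing with these, we answer Question~\ref{Question}.

\begin{corollary}\label{CorPrim}
There is an absolute upper bound on $s$ for finite vertex-primitive $s$-arc-transitive digraphs that are not directed cycles.
\end{corollary}

Our proofs use the classification of finite simple groups and a compactness argument. They give no explicit function $f$, and they do not give the conjectured bound $2$ in Corollary~\ref{CorPrim}.

In Section~\ref{SecPre} we reduce Theorem~\ref{ThmMain} to two statements about subgroups of $H\times H$, namely Propositions~\ref{PropLarge} and~\ref{PropRigid}. They are proved together by induction on $\ell(H)$ in Sections~\ref{SecKernel} and~\ref{SecLarge}. Corollary~\ref{CorPrim} is proved in Section~\ref{SecPrim}.

\section{Preliminaries}\label{SecPre}

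All groups other than automorphism groups of infinite digraphs are finite. For a group $Y$, let $\Fit(Y)$ be its Fitting subgroup, $\OO_p(Y)$ its largest normal $p$-subgroup, and $\ab(Y)$ the product of the orders of its abelian composition factors. If $X=N/N'$ is a factor of a chief series of $H$ and $Y\leq H$, put $Y_X=(Y\cap N)N'/N'$. We say that $Y$ \emph{covers} $X$ if $Y_X=X$. The groups $Y_X$ are the factors of a normal series of $Y$, and $|H:Y|=\prod_X|X:Y_X|$.

\subsection{Two families of digraphs}
\ \vspace{1mm}

These examples are not needed in the proofs. For $c=2$, compare the first with the doubling construction of Chen and Praeger~\cite{CP}.

\begin{example}\label{ExLower}
By~\cite{GLX2017} there is a $(G,2)$-arc-transitive digraph $\Sigma$ with vertex-stabilizer $\Alt(6)$. On $V(\Sigma)^c\times\mathbb{Z}_c$, let $(x,i)\to(y,i+1)$ if $x_i\to y_i$ and $x_j=y_j$ for $j\neq i$. A $2c$-arc moves each coordinate along a $2$-arc. So this digraph is $(G\wr\mathbb{Z}_c,2c)$-arc-transitive, and its vertex-stabilizer $\Alt(6)^c$ has chief length $c$.
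\end{example}

\begin{example}\label{ExFaithful}
Let $s\geq2$, let $q\equiv1\pmod s$ be a large prime, and let $\zeta\in\mathbb{F}_q^\times$ have order $s$. Let $V$ be the $\mathbb{F}_q$-space with basis $\{e_x\mid x\in\mathbb{Z}_s^s\}$, let $t_i$ multiply $e_x$ by $\zeta^{x_i}$, and let $H=V\rtimes\langle t_1,\dots,t_s\rangle$. For $y\in\mathbb{Z}_s^{s-1}$, put
\[
V_y^-=\langle e_{(y,z)}\mid z\in\mathbb{Z}_s\rangle,\qquad V_y^+=\langle e_{(z,y)}\mid z\in\mathbb{Z}_s\rangle.
\]
Choose $\gamma\in\mathrm{GL}(V)$ mapping each $V_y^-$ onto $V_y^+$, and linear forms $\lambda_y$ vanishing on $V_{y'}^-$ for $y'\neq y$, such that:
\begin{enumerate}[{\rm(i)}]
\item the forms $\lambda_y\circ\gamma^j$ with $0\leq j<s$ are linearly independent;
\item neither $W=\bigcap_y\ker\lambda_y$ nor $W^\gamma$ contains any $e_x$.
\end{enumerate}
Both conditions are Zariski open, and (ii) can clearly be met. Condition (i) holds when $\gamma$ maps $e_{(y,z)}$ to $e_{(z+1,y)}$ and the $\lambda_y$ are the coordinates at those $x$ whose entries sum to $0$. Hence both hold at once for some choice when $q$ is large.

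Let $A=W\langle t_1,\dots,t_{s-1}\rangle$ and $B=W^\gamma\langle t_2,\dots,t_s\rangle$. Then $\gamma$ and $t_i\mapsto t_{i+1}$ define an isomorphism $\varphi\colon A\to B$. By (i), the domain of $\varphi^s$ has index $|H:A|^s$. So the HNN extension $G$ of $H$ along $\varphi$ is transitive on the $s$-arcs of its directed Bass--Serre tree. Every nontrivial normal subgroup of $H$ contains some $e_x$, so $A$ and $B$ are core-free by (ii). Thus $G_v=H$ is faithful on both neighborhoods of $v$. As $G$ is residually finite, the tree has finite quotients with the same properties.
\end{example}

\subsection{Correspondences}
\ \vspace{1mm}

A \emph{correspondence} on a group $H$ is a subgroup $R$ of $H\times H$. We regard it as a binary relation, with inverse $R^{-1}$ and powers $R^n$, and we identify an automorphism with its graph. For $M\leq H$, let $RM=\{x\mid(x,y)\in R\text{ for some }y\in M\}$. For $n\geq1$, put
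\[
A_n=R^nH,\quad B_n=R^{-n}H,\quad K_n=R^n1,\quad L_n=R^{-n}1,\quad D_n=A_n\cap B_n.
\]
The groups $A_n$, $B_n$ decrease with $n$, and the \emph{kernels} $K_n$, $L_n$ increase. By Goursat's lemma, $R^n$ defines an isomorphism $A_n/K_n\to B_n/L_n$. It maps $A_{n+m}/K_n$ onto $(A_m\cap B_n)L_n/L_n$. Taking $m=n$ and using symmetry, we get
\begin{equation}\label{EqDouble}
\begin{gathered}
A_{2n}/K_n\cong D_nL_n/L_n,\\
|B_n:D_nL_n|=|A_n:A_{2n}|,\qquad|A_n:D_nK_n|=|B_n:B_{2n}|.
\end{gathered}
\end{equation}
Similarly $|A_1:A_{m+1}|=|B_1:(A_m\cap B_1)L_1|$. This gives $|H:A_n|\leq|H:A_1|^n$, and
\begin{equation}\label{EqGrowth}
|H:A_n|\geq\big(|H:A_1|/|L_1|\big)^n\quad\text{if }H=A_nB_n.
\end{equation}
The \emph{defect} of $R$ is $\delta(R)=\log|H:A_1|+\log|K_1|$. We have $\delta(R^{-1})=\delta(R)$ and $\delta(R^n)\leq n\delta(R)$, and $\delta(R)=0$ if and only if $R$ is an automorphism.

If $N\trianglelefteq H$, then the image of $R$ is a correspondence on $H/N$, said to be \emph{induced} by $R$. Its kernel $K_n$ is $M_n/N$, where
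\begin{equation}\label{EqQuotient}
M_0=N\quad\text{and}\quad M_{n+1}=(RM_n)N.
\end{equation}

The next lemma is a form of the factorization criterion in~\cite[Lemma~2.2]{GX2018}. The condition $H=A_nB_n$ is a finite analogue of one in Willis's theory of tidy subgroups~\cite{Willis}, which M\"oller~\cite{Moller} related to arc-transitivity.

\begin{lemma}\label{LemDigraph}
Let $\Gamma$ be a $(G,s)$-arc-transitive digraph of valency $k$ with $H=G_v$ finite. Take $g\in G$ with $v\to v^g$, and let $R=\{(x,x^g)\mid x,x^g\in H\}$. Then $R$ has trivial kernels, and if $2n\leq s$ then $H=A_nB_n$ and $|H:A_n|=k^n$.
\end{lemma}

\begin{proof}
Put $v_i=v^{g^i}$. Then $A_n$ and $B_n=A_n^{g^n}$ are the stabilizers of the $n$-arcs $(v_{-n},\dots,v_0)$ and $(v_0,\dots,v_n)$. If $2n\leq s$, then $A_n$ is transitive on the $k^n$ different $n$-arcs starting at $v$.
\end{proof}

For $M\leq Y$, regard $Y$ as a group with operator group $M$, acting by conjugation. Fix a property of an $M$-composition factor $X$ that depends only on $X$ and the group of automorphisms induced on it by $M$. Let $\lambda(M,Y)$ be the sum of $\log|X|$ over the factors with this property in an $M$-composition series of $Y$. By the Jordan--H\"older theorem, this is well defined.

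\begin{lemma}\label{LemTransfer}
If $M\leq B_1$, then $\lambda(RM,A_1)\leq\lambda(M,B_1)+\log|K_1|$.
\end{lemma}

\begin{proof}
The group $\{(x,y)\in R\mid y\in M\}$ acts on $A_1$ as $RM$ and on $B_1$ as $M$. The isomorphism $A_1/K_1\to B_1/L_1$ commutes with these actions.
\end{proof}

\subsection{Technical lemmas}
\ \vspace{1mm}

The classification of finite simple groups enters the proof of Theorem~\ref{ThmMain} only through the following three lemmas. We use Liebeck's theorem~\cite{Liebeck} that an almost simple primitive group of degree $m$ has order less than $m^9$, unless its socle is alternating and acts on subsets or partitions, or is classical and acts on subspaces or pairs of subspaces. Here the action of $\Sp_{2r}(q)$ on the cosets of $\mathrm{O}_{2r}^\pm(q)$, for $q$ even, counts as a subspace action.

\begin{lemma}\label{LemFitting}
There is a constant $b$ such that the following hold for all groups $Y\leq G$:
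\begin{enumerate}[{\rm(a)}]
\item $\ab(Y)\leq\ab(G)|G:Y|^b$;
\item $|\Fit(Y):\Fit(Y)\cap\Fit(G)|\leq|G:Y|^b$, and hence $|\OO_p(Y):\OO_p(Y)\cap\OO_p(G)|\leq|G:Y|^b$ for every prime $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Both sides are multiplicative over a normal subgroup and its quotient, and the inequality composes along chains of subgroups. By induction on $|G|$, we may therefore assume that $G$ is nonabelian simple and $Y$ is maximal. By Liebeck's theorem, three cases remain. For the stabilizer of a subset in $\Alt(d)$, the number $\ab(Y)$ is bounded. For the stabilizer of a partition, $\ab(Y)\leq24^d$ and the index is at least exponential in $d$. Finally, let $G$ be classical of dimension $d$ over $\mathbb{F}_q$, and let $Y$ stabilize a subspace of dimension or codimension $r\leq d/2$. Then $\log\ab(Y)$ is at most, and $\log|G:Y|$ is at least, a positive constant multiple of $rd\log q$. This proves (a) with some exponent $b_0$.

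(b) Again we may assume that $Y$ is maximal, say of index $m$ and with core $N$. Then $\Fit(Y)\cap N\leq\Fit(N)\leq\Fit(G)$. By a theorem of Pyber~\cite[Theorem~2.10]{Pyber}, every primitive group $P$ of degree $m$ satisfies $\ab(P)\leq m^4$. Hence $|\Fit(Y)N/N|\leq\ab(Y/N)\leq m^{b_0+4}$, and we take $b=b_0+4$.
\end{proof}

\begin{lemma}\label{LemGen}
For each prime $p$, every group $K$ has two $p'$-subgroups that generate a subgroup of $p$-power index.
\end{lemma}

\begin{proof}
A nonabelian simple group is generated by an involution and a Sylow $2$-subgroup~\cite{Guralnick}. It is also generated by an involution $x$ and an element $y$ of prime order~\cite{King}. This prime must be odd, and $\langle y,y^x\rangle$ is normal. So the group is generated by two Sylow $r$-subgroups for some prime $r\neq p$.

Let $N$ be a minimal normal subgroup of $K$, and by induction let $Y_1/N$ and $Y_2/N$ be suitable subgroups of $K/N$. If $N$ is a $p$-group, put $S_1=S_2=1$. Otherwise let $S_1,S_2$ be Sylow $r$-subgroups of $N$ that generate $N$, with $r\neq p$. By the Frattini argument we can choose $W_i\leq\Nor_{Y_i}(S_i)$ minimal subject to $NW_i=Y_i$. Then $W_i\cap N$ lies in the Frattini subgroup of $W_i$, so $W_i$ is a $p'$-group. The subgroups $S_1W_1$ and $S_2W_2$ are as required.
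\end{proof}

\begin{lemma}\label{LemFactn}
There are a constant $\varepsilon_0>0$ and, for each nonabelian simple group $T$, a number $t(T)\geq|T|^{1/2}$ with the following property. Let $P,P'$ be proper subgroups of $T$ of index at most $|T|^{\varepsilon_0}$ such that $T\subseteq\Nor_{\Aut(T)}(P')\Nor_{\Aut(T)}(P)$. Then exactly one of $P,P'$ has a nonabelian composition factor of order at least $t(T)$.
\end{lemma}

\begin{proof}
Let $G=T\Nor_{\Aut(T)}(P)\cap T\Nor_{\Aut(T)}(P')$, $M=\Nor_G(P)$ and $M'=\Nor_G(P')$. Then $G=TM=TM'=M'M$, and $M,M'$ are core-free of index at most $|T|^{\varepsilon_0}$. For small $\varepsilon_0$, this forces $T$ to be alternating of large degree or classical of large dimension.

Let $T=\Alt(d)$. By~\cite[Theorem~D]{LPS}, up to interchanging $M$ and $M'$, there is $j\leq5$ such that $\Alt(d-j)\leq M\leq\Sym(d-j)\times\Sym(j)$ and $M'$ is $j$-homogeneous. By Liebeck's theorem or Bochert's bound~\cite[Theorem~3.3B]{DM}, $M'$ is imprimitive. So $j=1$, $P=\Alt(d-1)$ and $|P'|<|P|$. We take $t(T)=|\Alt(d-1)|$.

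Let $T$ be classical. Any maximal overgroups of $M$ and $M'$ form a core-free maximal factorization of $G$, and in large dimension these are listed in~\cite[Theorem~A and Table~1]{LPS}. In every row but one, some factor meets $T$ in a subgroup of order at most $|T|^{4/5}$. The exception has $T=\Sp_{2r}(q)$, $q\in\{2,4\}$, and factors $\mathrm{O}^+_{2r}(q)$ and $\mathrm{O}^-_{2r}(q)$. Thus every maximal overgroup of $M$ is of orthogonal type, and so $M$ is irreducible. Let $\Omega$ be the socle of one such overgroup. If $\Omega\not\leq M$, then $M$ lies in an irreducible core-free maximal subgroup of $M\Omega$ of index at most $|T|^{\varepsilon_0}$, contrary to Liebeck's theorem. So $\Omega\leq M$, and therefore $\Omega\leq P$. The same holds for $P'$ with the opposite sign. We take $t(T)$ to be the larger of the two distinct numbers $|\Omega^\pm_{2r}(q)|$.
\end{proof}

\subsection{Strategy to prove Theorem~\ref{ThmMain}}
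\ \vspace{1mm}

We argue with a sequence of counterexamples. To avoid passing repeatedly to subsequences, fix a nonprincipal ultrafilter on the positive integers. From now on, groups, correspondences and the numbers attached to them stand for sequences, whose index is suppressed. The integers $c$ and $n$ never depend on this index. A statement is said to hold if it holds on a set of indices in the ultrafilter, and $\lim$ is the limit along the ultrafilter.

We write $x=O(y)$ if $|x|\leq ay$ holds for some constant $a$, and $x=o(y)$ if it holds for every constant $a>0$. For positive $x$ and $y$, either $x=O(y)$ or $y=o(x)$. Implied constants may depend on $n$ unless we say otherwise.

A correspondence $R$ on $H$ is \emph{exact} if $H=A_nB_n$ holds for each $n$. Exactness passes to $R^{-1}$, to $R^n$ and to induced correspondences.

\begin{hypothesis}\label{Hyp}
Let $R$ be an exact correspondence on a group $H$, and let $\theta>0$ satisfy $\delta(R)=O(\theta)$. Call a positive integer $m$ \emph{small} if $\log m=O(\theta)$, and \emph{large} otherwise. A group is small or large according to its order.
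\end{hypothesis}

Under Hypothesis~\ref{Hyp}, the kernels are small and $A_n,B_n,D_n$ have small index. If $\ell(H)\leq c$, let $\sigma(H)$ be the sum of $\log|X|$ over the small factors $X$ of a chief series, so that $\sigma(H)=O(\theta)$. Let $C(H)$ be the intersection of the centralizers of the large factors.

\begin{proposition}\label{PropLarge}
Assume Hypothesis~$\ref{Hyp}$ with $\ell(H)\leq c$. Then:
\begin{enumerate}[{\rm(a)}]
\item $\log|H:A_1|\leq\sigma(H)$;
\item $R$ induces an automorphism of $H/C(H)$.
\end{enumerate}
\end{proposition}

Let $V$ be a finite $H$-set or a finite completely reducible $\mathbb{F}_pH$-module. By its \emph{constituents} we mean its orbits or its irreducible summands. The \emph{activity} of $M\leq H$ on a constituent is the proportion of points moved by $M$, or the proportion of the dimension taken up by nontrivial $M$-composition factors, respectively. We call $M$ \emph{almost trivial} on $V$ if its greatest activity on a constituent is $o(1)$.

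\begin{proposition}\label{PropRigid}
Let $R$ be an exact correspondence on $H$, where $\ell(H)\leq c$. Suppose that $H$ acts faithfully on a set or completely reducible $\mathbb{F}_pH$-module $V$, and that $K_n$ and $L_n$ are almost trivial on $V$ for each $n$. Then $R$ is an automorphism. In particular, this is so if the kernels are trivial.
\end{proposition}

The last sentence gives Theorem~\ref{ThmMain}. We have to allow nontrivial kernels because they appear on passing to quotients. In Section~\ref{SecKernel} we show that Proposition~\ref{PropLarge} for $c$ implies Proposition~\ref{PropRigid} for $c$. In Section~\ref{SecLarge} we apply Proposition~\ref{PropRigid} for $c-1$ to the groups that $H$ induces on its large chief factors, and deduce Proposition~\ref{PropLarge} for $c$.

\section{Almost trivial kernels}\label{SecKernel}

In the next two lemmas, $C$ is a single group acting faithfully on a set or completely reducible module. For a subset or subspace $U$, write $\|U\|$ for its size or dimension. A subgroup $Y$ is \emph{$\varepsilon$-sparse} if its fixed points $W^Y$ satisfy $\|W^Y\|\geq(1-\varepsilon)\|W\|$ for each constituent $W$. Thus $m$ subgroups that are $\varepsilon$-sparse generate an $m\varepsilon$-sparse subgroup.

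For sets, the first lemma is a case of Shearer's inequality~\cite{CGFS}. We prove it by a measuring argument in the style of~\cite{CD}.

\begin{lemma}\label{LemShearer}
If $Y\leq C$ is $\varepsilon$-sparse and $M\leq C$, then $|M\cap Y^y|\leq|M|^\varepsilon$ for some $y\in C$.
\end{lemma}

\begin{proof}
Let $W_1,\dots,W_r$ be the constituents. Let $M_j$ be the group induced on $W_j$ by the kernel of $M$ on $W_1,\dots,W_{j-1}$. Then $|M|=\prod_j|M_j|$ and
\[
|M\cap Y^y|\leq\prod_j|\Cen_{M_j}((W_j^Y)^y)|,
\]
where $\Cen$ denotes the pointwise stabilizer. For a subset or subspace $U$ of $W_j$, put
\[
\phi(U)=\frac1{|C|}\sum_{y\in C}\log|\Cen_{M_j}(U^y)|-\Big(1-\frac{\|U\|}{\|W_j\|}\Big)\log|M_j|.
\]
Write $U\vee U'$ for the union or sum. Its pointwise stabilizer is the intersection of those of $U$ and $U'$, while that of $U\cap U'$ contains their product. Hence
\[
\phi(U\vee U')+\phi(U\cap U')\geq\phi(U)+\phi(U').
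\]
So there is a unique largest $U$ maximizing $\phi$. It is $C$-invariant, and hence is empty, zero or $W_j$. As $\phi$ vanishes there, $\phi(W_j^Y)\leq0$. Summing over $j$, the average of $\log|M\cap Y^y|$ is at most $\varepsilon\log|M|$.
\end{proof}

\begin{lemma}\label{LemSparse}
For each $c$ and $0<\eta\leq1$ there is $\varepsilon>0$ with the following property. Suppose that $C$ has a normal series $1=N_0\leq\dots\leq N_c=C$ in which each factor is central in $C$ or has order at most $e^\sigma$, where $\sigma\geq0$. Then every $\varepsilon$-sparse subgroup $Y$ satisfies $\log|Y|\leq\eta\sigma$.
\end{lemma}

\begin{proof}
Take an integer $m\geq2+2/\eta$, and let $\varepsilon=1/(2m^c)$. Suppose that $Y\leq N_j$ is $\varepsilon'$-sparse, where $j\geq1$, $\varepsilon'\leq1/(2m)$ and $\log|Y|>\eta\sigma$. A subgroup $J$ generated by at most $m$ conjugates of $Y$ is $\frac12$-sparse. By Lemma~\ref{LemShearer}, $|\langle J^y,Y\rangle|\geq|J||Y|^{1/2}$ for some $y$. So some $m$ conjugates of $Y$ generate a subgroup $J\leq N_j$ with $|J|\geq|Y|^{m/2}$.

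The image of $J$ in $N_j/N_{j-1}$ has order at most $|Y|$ if this factor is central, and at most $e^\sigma$ otherwise. In both cases the order is at most $|Y|^{1/\eta}$. Thus $J\cap N_{j-1}$ is an $m\varepsilon'$-sparse subgroup of order at least $|Y|$.

If the lemma failed, then $c$ applications of this step would give a nontrivial subgroup of $N_0$.
\end{proof}

\begin{lemma}\label{LemRigid}
If Proposition~$\ref{PropLarge}$ holds for $c$, then so does Proposition~$\ref{PropRigid}$.
\end{lemma}

\begin{proof}
Let $H$, $R$ and $V$ be as in Proposition~\ref{PropRigid}, and suppose that $\delta(R)>0$. Put $\theta=\delta(R)$, $\sigma=\sigma(H)$ and $C=C(H)$. Applying Proposition~\ref{PropLarge} to $R^{\pm n}$ gives
\begin{equation}\label{EqBounded}
\log|H:A_n|\leq\sigma\quad\text{and}\quad\log|H:B_n|\leq\sigma,
\end{equation}
as well as $H=CA_n=CB_n$ and $K_n,L_n\leq C$. Here $\sigma=O(\theta)$ does not depend on $n$. It suffices to prove that
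\begin{equation}\label{EqThin}
\log|K_1|=o(\theta)\quad\text{and}\quad\log|L_1|=o(\theta).
\end{equation}
Indeed, \eqref{EqGrowth} and~\eqref{EqBounded} then give $\log|H:A_1|\leq\sigma/n+o(\theta)$ for each $n$, so that $\delta(R)=o(\theta)$, which is absurd.

Intersecting a chief series of $H$ with $C$ gives a series as in Lemma~\ref{LemSparse}. Let $W$ be a constituent of $H$ on $V$. Since $H=CA_n$, the constituents of $C$ on $W$ are conjugate under $A_n$ (up to isomorphism, by Clifford's theorem, in the module case). As $K_n\trianglelefteq A_n$, the activity of $K_n$ on each of them equals its activity on $W$. So $K_n$, and likewise $L_n$, is almost trivial with respect to the constituents of $C$.

\smallskip
\noindent\textbf{Case~1:} $V$ is a set.
Then $K_1$ and $L_1$ are $o(1)$-sparse subgroups of $C$, and Lemma~\ref{LemSparse} gives~\eqref{EqThin}.

\smallskip
\noindent\textbf{Case~2:} $V$ is an $\mathbb{F}_pH$-module.
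Then $\OO_p(H)=1$. By Maschke's theorem, the $p'$-subgroups of $K_n$ are $o(1)$-sparse in $C$, and so is the group generated by two of them. Lemmas~\ref{LemGen} and~\ref{LemSparse} give $\log|K_n|_{p'}=o(\theta)$. Applying Lemma~\ref{LemFitting}(b) to a Sylow $p$-subgroup of $K_n$, and arguing likewise for $L_n$, we obtain
\begin{equation}\label{EqUnipotent}
\log|K_n:\OO_p(K_n)|=o(\theta)\quad\text{and}\quad\log|L_n:\OO_p(L_n)|=o(\theta).
\end{equation}

Let $U=\langle\OO_p(K_n),\OO_p(L_n)\rangle$. Take a Sylow $p$-subgroup $P$ of $H$ containing $\OO_p(K_n)$. Since $H=A_nB_n$, we have $\OO_p(L_n)\leq P^{xy}$ for some $x\in A_n$ and $y\in B_n$. Then $U\leq P^x$, so $U$ is a $p$-group. As $D_n$ normalizes $U$, the product $Y=UD_n$ is a subgroup with $U\leq\OO_p(Y)$.

The subgroups $A'=\OO_p(K_n)D_n$ and $B'=\OO_p(L_n)D_n$ of $Y$ intersect in $D_n$. Hence $|H:Y|\leq|A_n:A'||B_n:B'|$. By Lemma~\ref{LemFitting}(b), \eqref{EqDouble} and~\eqref{EqUnipotent},
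\[
\log|U|\leq b\log|H:Y|\leq b\log|A_n:A_{2n}|+b\log|B_n:B_{2n}|+o(\theta).
\]
Put $z_n=\lim\theta^{-1}\log(|H:A_n||H:B_n|)$. Since $K_1\leq K_n$, we deduce from~\eqref{EqUnipotent} that
\[
\lim\theta^{-1}\log|K_1|\leq b(z_{2n}-z_n).
\]
The real sequence $(z_n)$ is nondecreasing, and it is bounded by~\eqref{EqBounded}. So the right side tends to $0$ as $n\to\infty$. The same applies to $L_1$, and~\eqref{EqThin} follows.
\end{proof}

\section{Large chief factors}\label{SecLarge}

\subsection{Nonabelian factors}
\ \vspace{1mm}

For use in Section~\ref{SecPrim}, we do not restrict the number of abelian chief factors in the next lemma.

\begin{lemma}\label{LemNonab}
Assume Hypothesis~$\ref{Hyp}$, and fix a chief series of $H$ with $O(1)$ nonabelian factors. Let $\Omega$ be the set of simple direct factors of these. Suppose that the permutation group $H^\Omega$ has chief length at most $c$, and that Proposition~$\ref{PropRigid}$ holds for $c$. Then, for each $n$, the group $D_n$ covers each large nonabelian factor of the series and is transitive on its simple direct factors.
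\end{lemma}

\begin{proof}
We treat the large nonabelian factors in decreasing order of size. So let $X_0$ be one of them, put $\xi=\log|X_0|$, and assume the conclusion for all nonabelian factors $X$ with $\xi=o(\log|X|)$. Note that $\theta=o(\xi)$.

Give $T\in\Omega$ the \emph{weight} $\log|T|$. If $T$ is a direct factor of $X$ and $Y\leq H$, let $P_T(Y)$ be the projection of $Y_X$ to $T$. For a number $t$, let $\beta_t(Y)$ be the sum of $\log|S|$ over the nonabelian composition factors $S$ of $Y$ with $|S|\geq t$. The function $\beta_t$ is additive on extensions and does not increase on passing to subgroups.

The group $Y_X$ has a series whose factors are normal subgroups of the groups $P_T(Y)$, with indices of product at most $|X:Y_X|$. So if $Y$ has small index, then
\begin{equation}\label{EqBeta}
\beta_t(Y)=\sum_{T\in\Omega}\beta_t(P_T(Y))+O(\theta),\qquad\sum_{T\in\Omega}\log|T:P_T(Y)|=O(\theta).
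\end{equation}

\smallskip
\noindent\textbf{Step~1:} $P_T(D_n)=T$ for all $T$ outside a set of weight $o(\xi)$.

Put $\gamma_t(Y)=\lim\xi^{-1}(\beta_t(H)-\beta_t(Y))$. Since the kernels are small, the isomorphism $A_n/K_n\cong B_n/L_n$ and~\eqref{EqDouble} give
\begin{equation}\label{EqGamma}
\gamma_t(A_n)=\gamma_t(B_n)\quad\text{and}\quad\gamma_t(D_n)=\gamma_t(A_{2n}).
\end{equation}
The real sequence $\gamma_t(A_n)$ is nondecreasing. It is bounded, because by assumption only the factors $X$ with $\log|X|=O(\xi)$ contribute. Hence $2\gamma_t(D_n)-\gamma_t(A_n)-\gamma_t(B_n)$ tends to $0$ as $n\to\infty$. By~\eqref{EqBeta}, this quantity equals
\begin{equation}\label{EqSum}
\lim\xi^{-1}\sum_{T\in\Omega}\big(\beta_t(P_T(A_n))+\beta_t(P_T(B_n))-2\beta_t(P_T(D_n))\big),
\end{equation}
in which every summand is nonnegative.

Fix a nonabelian factor $X$. Let $\widehat A$ and $\widehat B$ be the products of the groups $P_T(A_n)$ and $P_T(B_n)$ respectively, taken over the simple direct factors $T$ of $X$. They are normalized by $A_n$ and $B_n$ respectively. Take one such $T$ and an element $x\in T$, and write a preimage of $x$ in $H$ as $yz$ with $y\in B_n$ and $z\in A_n$. Then $(\widehat A,\widehat B^x)=(\widehat A,\widehat B)^z$. So the multiset of isomorphism types of the triples $(T,P_T(A_n),P_T(B_n))$ is unchanged when $P_T(B_n)$ is conjugated by $x$ in this one triple. Hence that triple keeps its isomorphism type. As $x$ is arbitrary,
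\[
T\subseteq\Nor_{\Aut(T)}(P_T(B_n))\,\Nor_{\Aut(T)}(P_T(A_n)).
\]

Let $\Delta_n$ be the set of simple direct factors $T$ of $X$ such that $P_T(A_n)$ or $P_T(B_n)$ is proper. By~\eqref{EqBeta}, those for which one of the two indices exceeds $|T|^{\varepsilon_0}$ have total weight $O(\theta)$. For any other $T\in\Delta_n$, exactly one of $P_T(A_n)$ and $P_T(B_n)$ has a nonabelian composition factor of order at least $t$. Here $t=|T|$ if just one of them is proper, and $t=t(T)$ if both are, by Lemma~\ref{LemFactn}. Then $\beta_t(P_T(D_n))=0$, and the summand of~\eqref{EqSum} at $T$ is at least $\frac12\log|T|$.

Let $w_n$ be the weight of $\Delta_n$. Using~\eqref{EqSum} for these two values of $t$, we see that $\lim w_n/\xi$ tends to $0$ as $n\to\infty$. Since $\Delta_n$ increases with $n$, it follows that $w_n=o(\xi)$ for every $n$. This holds for each $X$, so $\gamma_t(A_n)=0$ for all $t$ and $n$. By~\eqref{EqGamma}, $\gamma_t(D_n)=0$. Taking $t=|T|$ for each $X$ in turn proves Step~1.

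\smallskip
\noindent\textbf{Step~2:} $T\leq(D_n)_X$ for all $T$ outside a set of weight $o(\xi)$.

Let $I$ be the set of simple direct factors $T$ of $X$ with $P_T(D_n)=T$, and let $J=(D_n)_X\cap\prod_{T\in I}T$. Since $J\trianglelefteq(D_n)_X$, its projection to each $T\in I$ is $1$ or $T$. By Scott's lemma (see~\cite[Theorem~4.16]{PS}), $J$ is a product of full diagonal subgroups with disjoint supports, say $r$ of them. As $J$ has small index in $\prod_{T\in I}T$, we have $(|I|-r)\log|T|=O(\theta)$. At least $|I|-2(|I|-r)$ of the supports are singletons, so Step~2 follows from Step~1.

\smallskip
\noindent\textbf{Step~3:} conclusion.

Let $\Omega'$ consist of the simple direct factors of those $X$ for which $\log|X|$ is not $o(\xi)$. For $M\leq H$, let $\nu(M)$ be the total weight of the members of $\Omega'$ moved by $M$. Define $\lambda(M,Y)$ using the $M$-composition factors that are nonabelian and not simple. By Step~2, if $Y\in\{A_1,B_1\}$ and $M\leq Y$, then $\lambda(M,Y)=\nu(M)+o(\xi)$. Since $RM=R(M\cap B_1)$, Lemma~\ref{LemTransfer} gives
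\[
\nu(RM)\leq\nu(M)+o(\xi)\quad\text{for all }M\leq H,
\]
and the same holds for $R^{-1}$. By~\eqref{EqQuotient}, the correspondence induced on $H^{\Omega'}$ has kernels that are almost trivial on $\Omega'$. So it is an automorphism, by Proposition~\ref{PropRigid}.

The same argument applies to every power of $R$. In particular, $A_{2n}$ induces all of $H^{\Omega'}$. Each element of $A_{2n}$ is related by $R^n$ to an element of $D_n$, and $R^n$ induces an automorphism of $H^{\Omega'}$. So $D_n$ also induces all of $H^{\Omega'}$, and is transitive on the simple direct factors of $X_0$. By Step~2, $(D_n)_{X_0}$ contains one of them, and hence all of them.
\end{proof}

\subsection{Abelian factors}
\ \vspace{1mm}

\begin{lemma}\label{LemAb}
Assume Hypothesis~$\ref{Hyp}$ with $\ell(H)\leq c$, and suppose that Proposition~$\ref{PropRigid}$ holds for $c-1$. Then $A_1$ covers each large abelian factor of a chief series of $H$, and acts irreducibly on it.
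\end{lemma}

\begin{proof}
Fix a prime $p$, and let $V\neq0$ be the direct sum of the large factors that are $p$-groups. For $M\leq H$, let $\mu(M)$ be the sum of $\log|W|$ over the nontrivial $M$-composition factors $W$ of $V$. Define $\lambda(M,Y)$ using the $M$-composition factors that are $p$-groups not centralized by $M$.

If $M\leq Y$ and $Y$ has small index, then $\lambda(M,Y)=\mu(M)+O(\theta)$. To see this, refine the series of $Y$ with factors $Y_X$. The small factors $X$ contribute at most $\sigma(H)$. A nonabelian factor $X$ contributes at most $b\log|X:Y_X|$, by Lemma~\ref{LemFitting}(a). For a large $p$-group $X$, the contributions of $Y_X$ and $X$ differ by at most $\log|X:Y_X|$. The other factors contribute nothing.

Now Lemma~\ref{LemTransfer} gives $\mu(RM)\leq\mu(M)+O(\theta)$ for all $M\leq H$, and the same holds for $R^{-1}$. Each constituent of $V$ is large. So, by~\eqref{EqQuotient}, the correspondence induced on $H/\Cen_H(V)$ has kernels that are almost trivial on $V$. The lowest nontrivial term of the chief series centralizes $V$, so $\ell(H/\Cen_H(V))\leq c-1$. Proposition~\ref{PropRigid} therefore gives $H=\Cen_H(V)A_1$.

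Thus $A_1$ is irreducible on each summand $X$ of $V$. The submodule $(A_1)_X$ has small index in the large group $X$, so it is nonzero and equals $X$.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmMain}}
\ \vspace{1mm}

\begin{proof}[Proof of Propositions~$\ref{PropLarge}$ and~$\ref{PropRigid}$]
Both are trivial for $c=0$. Assume them for $c-1$. By Lemma~\ref{LemRigid}, it suffices to prove Proposition~\ref{PropLarge} for $c$.

Fix a chief series of $H$. Its lowest nontrivial term acts trivially on the set $\Omega$ of Lemma~\ref{LemNonab}, so $\ell(H^\Omega)\leq c-1$. By Lemmas~\ref{LemNonab} and~\ref{LemAb}, every large factor is covered by $A_1$ and is a chief factor of $A_1$. This proves~(a).

Part (a) already shows that an exact correspondence $R'$ with trivial kernels, on a group $H'$ with $\ell(H')\leq c$, is an automorphism. Otherwise take $\theta=\delta(R')>0$. Then~\eqref{EqGrowth}, together with (a) for $(R')^n$, gives $n\theta\leq\sigma(H')$ for every $n$, whereas $\sigma(H')=O(\theta)$.

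For (b) we may assume that there is a large factor. Let $\tau$ be the least order of one, and put $C=C(H)$. By the above, the chief factors of $A_1$ of order at least $\tau$ are precisely the large chief factors of $H$. Since $|K_1|<\tau$, they are also the chief factors of $A_1/K_1$ of order at least $\tau$. So $K_1\leq C$, and $(C\cap A_1)/K_1$ is their common centralizer in $A_1/K_1$. By symmetry, $(C\cap B_1)/L_1$ has the same description in $B_1/L_1$. Hence for $(x,y)\in R$ we have $x\in C$ if and only if $y\in C$. The correspondence induced on $H/C$ therefore has trivial kernels, and is an automorphism by the previous paragraph.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{ThmMain}$]
If the theorem fails, then for some $c$ there is a sequence of $(G,s)$-arc-transitive digraphs of valency at least $2$ with $\ell(G_v)\leq c$ and $s\to\infty$. Lemma~\ref{LemDigraph} gives an exact correspondence on $G_v$ with trivial kernels and $A_1\neq G_v$. This contradicts Proposition~\ref{PropRigid}.
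\end{proof}

\section{Vertex-primitive digraphs}\label{SecPrim}

Suppose that Corollary~\ref{CorPrim} is false. By~\cite[Corollary~1.6]{GX2018}, there is a sequence of counterexamples with $s\to\infty$ in which the primitive group is almost simple. There are only finitely many sporadic groups, and $s\leq2$ for the socles listed after Question~\ref{Question}. So the socle is unitary or orthogonal. It is transitive on $(s-1)$-arcs by~\cite[Corollary~2.11]{GX2018}. We may therefore work under the following hypothesis.

\begin{hypothesis}\label{HypPrim}
Let $\Gamma$ be a $G$-vertex-primitive digraph of valency $k\geq2$, where $G$ is almost simple with socle $S$, either unitary of dimension $d\geq3$ or orthogonal of dimension $d\geq7$, with field parameter $q$. Suppose that $\Gamma$ is $(S,n)$-arc-transitive for each $n$. Take an arc $v\to w$ and $g\in S$ with $v^g=w$. Let $H=S_v$, let $R$ be as in Lemma~\ref{LemDigraph}, and let $\theta=\log k$.
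\end{hypothesis}

Then Hypothesis~\ref{Hyp} holds, $\log|H:A_n|=n\theta$, and $H$ is large. Moreover $S=\langle H,g\rangle$ as $\Gamma$ is connected, and $G=\langle G_v,G_w\rangle$ as $G_v$ is maximal. Let $E$ be the product of the components (subnormal quasisimple subgroups) of $H$.

\begin{lemma}\label{LemList}
Under Hypothesis~$\ref{HypPrim}$, one of the following holds:
\begin{enumerate}[{\rm(a)}]
\item $H$ is parabolic;
\item $H$ has $O(1)$ nonabelian chief factors, $\ell(H^\Omega)=O(1)$ with $\Omega$ as in Lemma~$\ref{LemNonab}$, and $\log\ab(H)=O(\log|E/\ZZ(E)|)$; moreover, either $H/E$ is solvable, or $\Cen_H(E)$ is solvable and $G_v$ is transitive on the components of $H$;
\item $H$ is of type $\GU_1(q^d)$ with $d$ an odd prime;
\item $H$ has an abelian normal subgroup of index $O(1)$;
\item $H$ is of type $\GU_1(q)\wr\Sym(t)$ or $\mathrm{O}_2^\pm(q)\wr\Sym(t)$, and neither $q$ nor $t$ is $O(1)$.
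\end{enumerate}
\end{lemma}

\begin{proof}
We use Aschbacher's theorem~\cite{Aschbacher} and the structures given in~\cite[Chapter~4]{KL}, together with~\cite{Kleidman} when $G$ involves triality. By Theorem~\ref{ThmMain}, we may discard every case with $\ell(H)=O(1)$. This removes the groups of bounded order and the class $\mathcal{C}_6$.

Suppose that $H$ is of a type $\Lambda\wr\Sym(t)$ in $\mathcal{C}_2$ or $\mathcal{C}_7$. If $\Lambda$ is nonsolvable, then $H$ has $t$ or $2t$ components, on which it induces a subgroup of bounded index in $\Sym(t)$ or $\Sym(2)\wr\Sym(t)$. Also $\ab(H)\leq q^{O(t)}$ and $|E/\ZZ(E)|\geq q^t$. So (b) holds, with the first alternative if $t\leq4$ and the second if $t\geq5$. If $\Lambda$ is solvable of bounded order, then $H$ is a quotient of a subgroup of bounded index in $\Lambda\wr\Sym(t)$. Then $\ell(H)=O(1)$, because for large $t$ a natural permutation module for $\Alt(t)$ has at most three composition factors. Otherwise $\Lambda$ is $\GU_1(q)$ or $\mathrm{O}_2^\pm(q)$ with $q$ unbounded, giving (d) or (e).

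The remaining non-parabolic types are those in (c), the type $\mathrm{O}_2^-(q^2)\times\mathrm{O}_2^-(q^2)$ in $\POmega_8^+(q)$, which satisfies (d), and groups with between one and four components. In the last case $H/E$ is solvable and $\ab(H)$ is at most a fixed power of $|E/\ZZ(E)|$, so (b) holds.
\end{proof}

In cases (b) and (e), Lemma~\ref{LemNonab} applies to $H$. If $\ab(H)$ were small, it would give $\log|H:A_n|=O(\theta)$ with a constant independent of $n$. Hence
\begin{equation}\label{EqAbLarge}
\ab(H)\text{ is large in cases (b) and (e).}
\end{equation}

\subsection{Parabolic subgroups}
\ \vspace{1mm}

\begin{lemma}\label{LemPar}
Case~{\rm(a)} of Lemma~$\ref{LemList}$ does not occur.
\end{lemma}

\begin{proof}
It suffices to choose $g$ with $g^m\in H$ for a fixed $m$. For then some $m$-arc, and hence every $m$-arc, ends where it starts, which forces $k=1$.

By the Bruhat decomposition we may take $g$ to represent an element of the Weyl group. For $S=\POmega_8^+(q)$ this group has order $192$, and we are done. Otherwise $H$ is the stabilizer of a totally singular subspace. The Weyl group has type $B_r$ or $D_r$, and $v,w$ correspond to signed subsets $I,J$ of $\{1,\dots,r\}$ of equal size. Some signed permutation $h$ of order $2$ interchanges $I$ and $J$. If $h$ is not in the Weyl group, then $|I|<r$, and we precede $h$ by a sign change at a coordinate not used by $I$. In either case some element of the Weyl group of order dividing $4$ maps $I$ to $J$, so we may take $m=4$.
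\end{proof}

\subsection{Subgroups with components}
\ \vspace{1mm}

\begin{lemma}\label{LemComp}
Case~{\rm(b)} of Lemma~$\ref{LemList}$ does not occur.
\end{lemma}

\begin{proof}
Let $E_0$ be the product of the components belonging to large chief factors of $H$. Then $E_0\trianglelefteq G_v$, and $E_0\neq1$ by~\eqref{EqAbLarge}. Under either alternative in (b), the nonabelian composition factors of $\Cen_H(E_0)$ have small total order.

Apply Lemma~\ref{LemNonab} to a chief series through $\ZZ(E_0)$ and $E_0$. As $E_0$ is perfect, we get $E_0\leq D_1$. Moreover, $A_1$ and $H$ have the same orbits on the components in $E_0$. Thus $E_0$ and $E_0^g$ are both normal subgroups of $B_1=A_1^g$ generated by components, and every $B_1$-orbit of components in $E_0^g$ gives a large nonabelian chief factor of $B_1$. An orbit outside $E_0$ would centralize $E_0$, which is impossible by the previous paragraph. So $E_0^g=E_0$, and $E_0$ is normal in $\langle H,g\rangle=S$, a contradiction.
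\end{proof}

\subsection{Normalizers of tori}
\ \vspace{1mm}

\begin{lemma}\label{LemTori}
Cases~{\rm(c)}, {\rm(d)} and~{\rm(e)} of Lemma~$\ref{LemList}$ do not occur.
\end{lemma}

\begin{proof}
In case (c), $H$ has a cyclic subgroup $Z\trianglelefteq G_v$ of index $d$ and order $(q^d+1)/((q+1)\gcd(d,q+1))$. The group $Z\cap Z^g$ is normal in both $G_v$ and $G_w$, so it is trivial. Hence $|Z|\leq kd$. From $k^3\leq|H|\leq kd^2$ we get $k\leq d$ and $|Z|\leq d^2$. This bounds $d$ and $q$, a contradiction.

In the other cases we find an abelian subgroup $Z$ of $H$, normal in $G_v$, such that
\begin{equation}\label{EqGoal}
H=\Cen_H(Z)A_1=\Cen_H(Z)B_1\quad\text{and}\quad Z\cap Z^g\neq1.
\end{equation}
This is impossible. Indeed, $Z\cap Z^g$ is normalized by $G_{vw}$, which contains $B_1=A_1^g$. So by~\eqref{EqGoal} it is normalized by $H$ and $H^g$, and hence by $G_v=HG_{vw}$ and $G_w=H^gG_{vw}$. It is then a nontrivial normal subgroup of $G$ fixing $v$.

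\smallskip
\noindent\textbf{Case~(d).}
Let $Z_0$ be an abelian normal subgroup of bounded index. Let $M$ be the union of those cosets $Z_0x$ for which $|Z_0:\Cen_{Z_0}(x)|$ is small. Then $M$ is a subgroup, and it is characteristic because it consists of the elements whose conjugacy class is small. For $x\in A_1$, the sizes of the classes of $x$ and $x^g$ in $H$ differ by a factor of at most $k$. So the correspondence induced on $H/M$ has trivial kernels, and $H=MA_1=MB_1$ by Proposition~\ref{PropRigid}.

The group $Z=\ZZ(M)$ contains $\Cen_{Z_0}(M)$, so it has small index in $H$. Hence so does $Z\cap Z^g$, and~\eqref{EqGoal} holds.

\smallskip
\noindent\textbf{Case~(e).}
Let $Z$ be the torus of $H$. It is obtained from $\mathbb{Z}_m^t$, where $m=q\pm1$, by passing to a subgroup of index at most $m$ and factoring out at most $m$ scalars. The group $H/Z$ has bounded index in $\Sym(t)$ or $\Sym(2)\wr\Sym(t)$, and has bounded chief length. It acts faithfully on the set $\Delta$ of $t$ coordinates or $2t$ signed coordinates, with orbits of size at least $t$. Put $\xi=\log|Z|$. Then $t=o(\xi)$, and $\theta=o(\xi)$ by~\eqref{EqAbLarge}.

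We have $(Z\cap A_1)^g\leq\Fit(B_1)$ and $|\Fit(H):Z|\leq2^t$. So Lemma~\ref{LemFitting}(b) gives
\begin{equation}\label{EqComm}
\log|Z:Z\cap Z^g|=o(\xi),
\end{equation}
and in particular $Z\cap Z^g\neq1$.

For $M\leq H$, put $\mu(M)=\log|Z:\Cen_Z(M)|$, and let $u$ be the number of points of $\Delta$ moved by $M$. Clearly $\mu(M)\leq u\log m$. By averaging, some $x\in M$ moves at least $u/2$ points, and considering its cycles gives $|[Z,x]|\geq(m/2)^{u/8}/m^2$. Therefore $\mu(M)=o(\xi)$ if and only if $u=o(t)$.

By~\eqref{EqComm}, $\mu(R^{\pm1}M)\leq\mu(M)+o(\xi)$ for all $M\leq H$. So, by~\eqref{EqQuotient}, the correspondence induced on $H/Z$ has kernels that are almost trivial on $\Delta$. Proposition~\ref{PropRigid} gives $H=ZA_1=ZB_1$, and~\eqref{EqGoal} holds.
\end{proof}

Lemmas~\ref{LemList}--\ref{LemTori} show that Hypothesis~\ref{HypPrim} cannot hold. This proves Corollary~\ref{CorPrim}.

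\end{document}
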